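\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Volume concentration and the period map for smooth 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Riemannian metric on a closed oriented $4$-manifold determines a maximal positive subspace of the second cohomology, represented by its self-dual harmonic forms. Scaduto proved, by stretching necks, that the subspaces so obtained are dense, and that all of them occur when $b^+=1$. We give a short proof of both results, in which the gluing theory of harmonic forms is replaced by a pointwise estimate for an explicit metric. The argument needs no hypothesis on $b^+$, and shows that the period map is always surjective. It also applies in every dimension divisible by four.
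\end{abstract}

\section{Introduction}

Throughout, $X$ denotes a closed oriented smooth $4$-manifold, assumed connected, and $v\cdot w$ denotes the intersection pairing on its de Rham cohomology $H^2(X)$. The subspaces of dimension $b^+(X)$ on which this pairing is positive definite form an open set $\Gr^+(H^2(X))$ in a Grassmannian. A Riemannian metric $g$ splits $H^2(X)$ orthogonally as $\mathcal{H}^+_g\oplus\mathcal{H}^-_g$, the classes of the self-dual and anti-self-dual harmonic forms. The pairing is positive definite on the first summand and negative definite on the second. This defines the \emph{period map}
\[
    \Pi_X:\mathrm{Met}(X)\longrightarrow \Gr^+(H^2(X)),\qquad g\longmapsto \mathcal{H}^+_g .
\]

The conjecture that $\Pi_X$ is onto appears in work of Katz; see \cite[Hypothesis 1.1]{katz} for $b^+=1$, and \cite[\S 1]{scaduto} for the general statement. When $b^+=1$, Hamilton \cite{hamilton} deduced that the image is dense from the near-symplectic forms of Gay and Kirby \cite{gk}. Scaduto removed the restriction on $b^+$, and our first purpose is to give a simpler proof of his theorem.

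\begin{theorem}[{\cite[Theorem 1.1]{scaduto}}]\label{thm:dense}
    The image of $\Pi_X$ is dense in $\Gr^+(H^2(X))$.
\end{theorem}

Here is the idea. A closed $2$-form $\omega$ satisfies $\|\omega\|_g^2\geq[\omega]\cdot[\omega]$, where $\|\cdot\|_g$ is the $L^2$ norm, and if equality nearly holds then $[\omega]$ is close to $\mathcal{H}^+_g$. So we never have to find a harmonic form; an upper bound for the norm of one closed representative is enough. We represent classes by Thom forms of surfaces, and take a metric that is very small except in the directions normal to those surfaces. Almost all of its volume lies near the points where the surfaces cross. The norms of the Thom forms can then be estimated by counting crossings.

Our metrics depend affinely on a set of weights, one for each surface. We can therefore interpolate between them with a partition of unity, and Brouwer's fixed point theorem gives the full conjecture.

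\begin{theorem}\label{thm:onto}
    Every element of $\Gr^+(H^2(X))$ equals $\mathcal{H}^+_g$ for some smooth metric $g$.
\end{theorem}

For $b^+=1$ or $b^-=1$, this is again due to Scaduto \cite[Theorem 1.2]{scaduto}. The minimal symplectic case with $b^+=1$ was known earlier from Li and Liu \cite{liliu}. Morelli's thesis \cite{morelli} presents Scaduto's method, and also treats the $4$-torus and the K3 surface. We know of no previous proof of the general case.

The proofs in \cite{scaduto} compute the limit of $\mathcal{H}^+_g$ as necks are stretched. They rely on Hodge theory for manifolds with cylindrical ends and on the gluing estimates of Cappell, Lee and Miller \cite{clm}; surjectivity further requires families of broken metrics parametrized by permutahedra. The only analysis in our proofs of Theorems \ref{thm:dense} and \ref{thm:onto} is the Hodge theorem on $X$ itself. Like those of \cite{scaduto}, the results extend to dimension $4k$ and to manifolds with boundary, as we explain in Remarks \ref{rem:4k} and \ref{rem:boundary}.

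Several ideas are borrowed. From \cite{scaduto} we keep the use of surfaces dual to an orthogonal rational basis, the standard removal of their intersections by tubing, and the plan of proving surjectivity by a topological argument on a finite-dimensional family of metrics. Pulling back a metric to a degenerate one, and then adding a small multiple of a background metric, is a familiar device in systolic geometry; see Babenko \cite{babenko} and Katz \cite{katz-cal}. The metrics themselves are analogous to the flat metrics that Thurston \cite{thurston} builds on a surface from two systems of curves, with one rectangle for each crossing.

\bigskip
\noindent\textbf{Conformal systoles}

\smallskip
\noindent The conformal systole of $(X,g)$ is the least $L^2$ norm of a non-zero harmonic $2$-form with integral periods. Its supremum over $g$ depends only on the integral intersection form, by \cite{hamilton} when $b^+=1$ and by \cite{scaduto} in general. Since the $L^2$ norm on harmonic forms is determined by the pairing and $\mathcal{H}^+_g$, Theorem \ref{thm:onto} sharpens this as follows.

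\begin{corollary}
    The set of all conformal systoles of metrics on $X$ depends only on the integral intersection form of $X$.
\end{corollary}

\noindent\textbf{Outline\;\;} Section \ref{sec:volume} constructs the metrics and proves Theorem \ref{thm:dense}. Section \ref{sec:families} lets the weights vary and proves Theorem \ref{thm:onto}.

\section{Concentrating volume}\label{sec:volume}

We begin by showing how the norm of a closed form controls the period point. We then construct metrics for which this norm can be estimated, and deduce Theorem \ref{thm:dense}.

Fix $H\in\Gr^+(H^2(X))$. Give $H^2(X)=H\oplus H^\perp$ the Euclidean norm
\[
    |a+b|^2=a\cdot a-b\cdot b\qquad (a\in H,\; b\in H^\perp).
\]
Taking graphs identifies the linear maps $H\to H^\perp$ of operator norm less than $1$ with $\Gr^+(H^2(X))$. Let $A_g$ be the map whose graph is $\mathcal{H}^+_g$. Thus $\Pi_X(g)=H$ exactly when $A_g=0$.

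\begin{lemma}\label{lem:energy}
    If a closed $2$-form $\omega$ has class $w=a+b$, with $a\in H$ and $b\in H^\perp$, then for every metric $g$,
    \[
        2\,|b-A_ga|^2\;\leq\; \|\omega\|_g^2-w\cdot w .
    \]
\end{lemma}

\begin{proof}
    Let superscripts $\pm$ denote components in $\mathcal{H}^\pm_g$. The class $y=b-A_ga\in H^\perp$ differs from $w$ by $a+A_ga\in\mathcal{H}^+_g$, so $y^-=w^-$. Hence
    \[
        |y|^2=-y\cdot y\leq -y^-\cdot y^-=-w^-\cdot w^-.
    \]
    The harmonic form minimizes the $L^2$ norm in its class, and therefore
    \[
        \|\omega\|_g^2\geq w^+\cdot w^+-w^-\cdot w^-=w\cdot w-2\,w^-\cdot w^-\geq w\cdot w+2|y|^2.\qedhere
    \]
\end{proof}

Next we choose surfaces. A collection of immersed oriented surfaces in $X$ is \emph{generic} if the only multiple points of its union are transverse double points. We call these points \emph{crossings}; each has a sign.

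\begin{lemma}\label{lem:surfaces}
    Given $v_1,\ldots,v_N\in H^2(X;\Q)$, there are an integer $q>0$ and a generic collection of immersed closed oriented surfaces $\Sigma_1,\ldots,\Sigma_N$ such that:
    \begin{enumerate}
        \item[\rm(i)] $\Sigma_i$ is Poincar\'e dual to $qv_i$ and has trivial normal bundle;
        \item[\rm(ii)] for each pair $i,j$, including $i=j$, all crossings of $\Sigma_i$ with $\Sigma_j$ have the same sign.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Choose $q$ so that each $qv_i$ is twice an integral class. Every integral homology class of dimension two is carried by an embedded oriented surface \cite[Prop.\ 1.2.3]{gs}, whose components can be joined by tubes. So we may start with connected surfaces $\Sigma_i$ dual to the $qv_i$. The normal Euler number of a generically immersed surface $\Sigma$ is $[\Sigma]\cdot[\Sigma]-2s$, where $s$ is the signed number of its self-crossings. Since $[\Sigma_i]\cdot[\Sigma_i]$ is even, we can make this number zero by inserting local kinks, each of which adds one self-crossing of whichever sign we like. Then perturb the collection to be generic.

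    Suppose two crossings of $\Sigma_i$ with $\Sigma_j$ have opposite signs. Join them by an embedded arc in $\Sigma_j$ whose interior avoids all crossings. At each end of the arc, remove a small disk from the transverse branch, which belongs to $\Sigma_i$. Replace the two disks by a thin tube, the normal circle bundle of $\Sigma_j$ over the arc. Because the signs are opposite, the new $\Sigma_i$ is oriented and homologous to the old one. It is still connected, the two crossings have disappeared, and none have been created. Repeating this gives (ii). The signed numbers of self-crossings have not changed, so the normal Euler numbers still vanish. As the surfaces are connected, (i) follows.
\end{proof}

Both theorems rest on the following estimate.

\begin{prop}\label{prop:metrics}
    Let $v_1,\ldots,v_N\in H^2(X;\Q)$ and $\eps>0$. There are closed forms $\tau_i$ representing the $v_i$, and smooth metrics $g_t$ depending continuously on $t\in[0,1]^N$, such that for all $t$ and all $I\subset\{1,\ldots,N\}$,
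    \begin{equation}\label{eq:main}
        \Big\|\sum_{i\in I}t_i\tau_i\Big\|_{g_t}^2\;\leq\;\eps+\sum_{i\in I}\sum_{j=1}^N t_it_j\,|v_i\cdot v_j| .
    \end{equation}
\end{prop}

\begin{example}
    Give $S^2\times S^2$ a product metric whose factors have areas $t_1,t_2>0$, and let $t_1\tau_1$ and $t_2\tau_2$ be the pulled back area forms. They are pointwise orthonormal and the volume is $t_1t_2$, so \eqref{eq:main} is an equality with $\eps=0$. The proof below imitates this product metric near every crossing.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop:metrics}]
    Take surfaces as in Lemma \ref{lem:surfaces}. By (i), their immersions extend to an orientation-preserving local diffeomorphism
    \[
        \iota:\bigsqcup_i\,\Sigma_i\times D\longrightarrow X,
    \]
    where $D\subset\R^2$ is a small open disk about $0$, with coordinates $x_1,x_2$. Call the points of $\iota^{-1}(p)$ the \emph{sheets} over $p\in X$. Through the local inverse of $\iota$, each sheet gives covectors $dx_1,dx_2\in T_p^*X$.

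    By compactness and the local injectivity of $\iota$, as $D$ shrinks, any two distinct sheets over the same point approach the two preimages of a crossing. We may therefore assume that there are at most two sheets over each point. We may also assume that if there are two, belonging to $\Sigma_i$ and $\Sigma_j$, then the product $dx_1\wedge dx_2\wedge dx_1'\wedge dx_2'$ of their covectors has the sign given by (ii).

    Choose a smooth function $\beta\geq0$ with compact support in $D$ and integral $1/q$. Summing over the sheets that belong to $\Sigma_i$, define smooth tensors on $X$ by
    \[
        \tau_i=\sum\beta\,dx_1\wedge dx_2,\qquad h_i=\sum\beta\,(dx_1^2+dx_2^2).
    \]
    The form $\tau_i$ is closed. It represents $v_i$, since $\int_X\eta\wedge\tau_i=\frac1q\int_{\Sigma_i}\eta$ for every closed $2$-form $\eta$. By our choice of $D$, the $4$-form $\tau_i\wedge\tau_j$ never changes sign, so
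    \begin{equation}\label{eq:nocancel}
        \int_X|\tau_i\wedge\tau_j|=|v_i\cdot v_j|\qquad\text{for all }i,j .
    \end{equation}
    Fix any metric $\bar g$ on $X$. For a small $\lambda>0$, to be chosen below, set
    \[
        h_t=\sum_{i=1}^N t_ih_i,\qquad g_t=h_t+\lambda\bar g .
    \]

    Let $\omega=\sum_{i\in I}t_i\tau_i$, and let $m(p)\leq2$ be the number of sheets over $p$ that belong to surfaces with index in $I$. To a sheet of $\Sigma_i$ over $p$, for any $i$, associate the linear map $\sqrt{t_i\beta}\,(dx_1,dx_2):T_pX\to\R^2$. These are the components of a map $L$ from $T_pX$ to a sum of at most two Euclidean planes. At $p$, the tensor $h_t$ is the pullback under $L$ of the Euclidean metric, and $\omega$ is the pullback of the sum of the area forms of $m(p)$ of the planes. Since $g_t\geq h_t$, the map $L$ has operator norm at most $1$ with respect to $g_t$, and hence so does the induced map on $2$-forms. The area forms are orthonormal, so $|\omega|^2_{g_t}\leq m$ pointwise, and
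    \begin{equation}\label{eq:volume}
        \|\omega\|^2_{g_t}\leq\int_X m\,\vol(g_t).
    \end{equation}

    The volume density $\vol(h)=\sqrt{\det h}$ is a continuous function of a positive \emph{semi}-definite tensor $h$. By compactness, $\vol(g_t)\to\vol(h_t)$ uniformly on $X\times[0,1]^N$ as $\lambda\to0$. We claim that
    \begin{equation}\label{eq:count}
        m\,\vol(h_t)=\sum_{i\in I}\sum_{j=1}^N t_it_j\,|\tau_i\wedge\tau_j| .
    \end{equation}
    Over a point with at most one sheet, both sides vanish. Over a point with two sheets, $\vol(h_t)=|\det L|$. If the sheets belong to $\Sigma_i$ and $\Sigma_j$ with $i\neq j$, then $t_it_j|\tau_i\wedge\tau_j|=|\det L|$, and this term appears on the right once for each of $i,j$ that lies in $I$. If both belong to $\Sigma_i$, then $t_i^2|\tau_i\wedge\tau_i|=2|\det L|$, and this term appears when $i\in I$. All other terms are zero, which proves \eqref{eq:count}.

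    By \eqref{eq:nocancel} and \eqref{eq:count}, the right side of \eqref{eq:volume} converges, uniformly in $t$ and $I$, to the double sum in \eqref{eq:main}. Any sufficiently small $\lambda$ therefore has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
    Subspaces defined over $\Q$ are dense in $\Gr^+(H^2(X))$, so it suffices to approximate such a subspace $H$. Apply Proposition \ref{prop:metrics} to an orthogonal rational basis $v_1,\ldots,v_N$ of $H$, and put $g=g_{(1,\ldots,1)}$. With $I=\{i\}$ we get $\|\tau_i\|^2_g\leq\eps+v_i\cdot v_i$. Lemma \ref{lem:energy} then gives $2|A_gv_i|^2\leq\eps$ for each $i$. Thus $A_g\to0$ as $\eps\to0$, which says that $\mathcal{H}^+_g\to H$.
\end{proof}

\section{Metric families and fixed points}\label{sec:families}

We now prove Theorem \ref{thm:onto} by running the preceding argument with parameters. Let $H\in\Gr^+(H^2(X))$ be arbitrary, and let $B$ be the compact convex set of linear maps $T:H\to H^\perp$ with operator norm $\|T\|\leq1/2$. We first find an approximate right inverse of the period map over $B$.

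\begin{prop}\label{prop:section}
    There is a continuous family of smooth metrics $g(T)$, $T\in B$, such that $\|T-A_{g(T)}\|\leq1/2$ for all $T\in B$.
\end{prop}

\begin{proof}
    Let $n=b^+(X)$. The Gram--Schmidt process gives a basis
    \[
        e_i(T)=a_i(T)+Ta_i(T),\qquad i=1,\ldots,n,
    \]
    of the graph of $T$, continuous in $T$, with $e_i\cdot e_j=\delta_{ij}$. The $a_i(T)$ form a basis of $H$. Given $\eps\in(0,1)$, compactness provides a finite open cover $\{U_\mu\}$ of $B$ and rational classes $v_{i\mu}$ such that
    \[
        |v_{i\mu}-e_i(T)|<\eps\qquad\text{for all }T\in U_\mu .
    \]
    Let $\{\rho_\mu\}$ be a partition of unity subordinate to this cover. Apply Proposition \ref{prop:metrics} to the entire collection $\{v_{i\mu}\}$, and let $g(T)$ be the metric with weights $t_{i\mu}=\rho_\mu(T)$.

    In what follows, implied constants are independent of $T$, of $\eps$, and of the cover. If $\rho_\mu(T)\rho_\nu(T)\neq0$, then $v_{i\mu}\cdot v_{j\nu}=\delta_{ij}+O(\eps)$. Hence, by \eqref{eq:main}, the closed form $\omega_i=\sum_\mu\rho_\mu(T)\tau_{i\mu}$ satisfies
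    \[
        \|\omega_i\|_{g(T)}^2\;\leq\;\eps+\sum_{j=1}^n\sum_{\mu,\nu}\rho_\mu(T)\rho_\nu(T)\,|v_{i\mu}\cdot v_{j\nu}|\;=\;1+O(\eps).
    \]
    Its class lies within $\eps$ of $e_i(T)$, so also $[\omega_i]\cdot[\omega_i]=1+O(\eps)$. From Lemma \ref{lem:energy} and $\|A_{g(T)}\|<1$ we obtain
    \[
        |(T-A_{g(T)})\,a_i(T)|=O(\sqrt\eps).
    \]
    The bases $\{a_i(T)\}$ form a compact family, independent of $\eps$. Therefore $\|T-A_{g(T)}\|=O(\sqrt\eps)$, and it remains to take $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:onto}]
    The map $g\mapsto A_g$ is continuous. Indeed, if $\omega$ is the $g$-harmonic form in the class $a+A_ga$, then Lemma \ref{lem:energy} for a second metric $g'$ gives
    \[
        2\,|A_ga-A_{g'}a|^2\leq\|\omega\|^2_{g'}-\|\omega\|^2_g,
    \]
    and the right side tends to zero as $g'\to g$ uniformly. By Proposition \ref{prop:section}, it follows that $T\mapsto T-A_{g(T)}$ is a continuous map from $B$ to itself. By Brouwer's theorem it has a fixed point $T$. Then $A_{g(T)}=0$, that is, $\mathcal{H}^+_{g(T)}=H$.
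\end{proof}

We close with the two extensions mentioned in the introduction.

\begin{remark}\label{rem:4k}
    Both theorems hold for the period map into $\Gr^+(H^{2k}(X))$ when $\dim X=4k$. In the proof of Proposition \ref{prop:metrics}, take $D\subset\R^{2k}$ and $\int_D\beta^k=1/q$, and put
    \[
        \tau_i=\sum\beta^k\,dx_1\wedge\cdots\wedge dx_{2k},\qquad h_i=\sum\beta\,(dx_1^2+\cdots+dx_{2k}^2),\qquad h_t=\sum_i t_i^{1/k}h_i .
    \]
    The components of $L$ become $(t_i^{1/k}\beta)^{1/2}(dx_1,\ldots,dx_{2k})$. The rest is unchanged, once we have Lemma \ref{lem:surfaces} for immersed $2k$-manifolds.

    For that lemma, two classical results replace the kinks. By Serre \cite{serre}, stable cohomotopy and cohomology of a finite complex agree rationally. Taking a regular preimage, a positive multiple of any $v\in H^{2k}(X;\Q)$ is thus dual to the projection $f:\Sigma\to X$ of a closed $2k$-manifold $\Sigma\subset X\times\R^r$ with framed normal bundle, for some $r$. The bundles $f^*TX$ and $T\Sigma\oplus\R^{2k}$ are stably isomorphic, and hence isomorphic, as their rank exceeds $\dim\Sigma$. By Hirsch \cite{hirsch}, in positive codimension every bundle monomorphism $T\Sigma\to TX$ is homotopic through monomorphisms to the derivative of an immersion. So $f$ is homotopic to an immersion with trivial normal bundle. Taking parallel copies gives a common multiple $q$ for all the $v_i$.

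    Now join components and cancel opposite crossings by tubes, as before. The normal bundles remain trivial. Indeed, the trace of each tubing is an oriented cobordism immersed in $X\times[0,1]$, homotopy equivalent to the old manifold with a $1$-cell attached, and an oriented normal framing extends over a $1$-cell.
\end{remark}

\begin{remark}\label{rem:boundary}
    Suppose $X$ is compact and connected with boundary, and consider metrics with cylindrical ends on its interior. By \cite[Prop.\ 4.9]{aps}, the $L^2$ harmonic forms, which decay exponentially, are identified with the image $\widehat H^2(X)$ of $H^2(X,\partial X)$ in $H^2(X)$. The resulting period map into $\Gr^+(\widehat H^2(X))$ is also surjective. Choose the surfaces in the interior, and let $\bar g$ have cylindrical ends. Then $\tau_i$, $h_i$ and $m$ have compact support, and the metrics $g_t$ all have the same cylindrical ends. An exponentially decaying closed form has the same class as its $L^2$ harmonic projection, so Lemma \ref{lem:energy} holds for such forms, and the proofs above use no others.
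\end{remark}

\end{document}
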